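\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\EE}{\mathbb{E}}

\begin{document}
\title[Stability of complete intersections]{Resultants, Semistable Pairs, and the Chow Stability of Smooth Complete Intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that every smooth nondegenerate complete intersection in projective space, other than a quadric hypersurface, is Chow stable in its given embedding. There is no restriction on the dimension, the degrees, or the characteristic. It follows that the moduli spaces of smooth complete intersections are quasi-projective over $\mathbb{Z}$, which answers a question of Benoist.
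\end{abstract}
\maketitle

\section{Statement of Main Results}

Let $\KK$ be an algebraically closed field and let $G=SL(N+1,\KK)$. A nonzero vector in a finite dimensional rational $G$-module is \emph{stable} if its orbit is closed and its stabilizer is finite. An effective cycle $X\subset\PP^N$ of codimension $c$ and degree $D$ determines, up to scale, a vector
\[
R_X\in H^0(\mathbb{G}(c-1,N),\mathcal{O}(D))
\]
which vanishes on the $(c-1)$-planes that meet $X$. This is the \emph{resultant}, or Chow form, of $X$.

\begin{definition}
$X\subset\PP^N$ is \textbf{Chow stable} if $R_X$ is stable.
\end{definition}

For $c=1$ the resultant is the equation of $X$, and one of the first theorems of Geometric Invariant Theory applies.

\begin{proposition}[Mumford {\cite[Proposition 4.2]{git}}]
A smooth hypersurface of degree at least three is Chow stable.
\end{proposition}

This article settles the corresponding problem in arbitrary codimension. Throughout we fix $1\leq c\leq N$ and integers
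\[
2\leq d_1\leq\dots\leq d_c,\qquad D:=d_1\cdots d_c,\qquad n:=N-c .
\]
A \emph{smooth complete intersection} is a smooth subscheme of $\PP^N$ of dimension $n$ defined by forms $F_1,\dots,F_c$ of these degrees.

\begin{theorem}\label{main}
Over any algebraically closed field, every smooth complete intersection of degree $D\geq3$ is Chow stable.
\end{theorem}

The conditions on the degrees are necessary. A smooth quadric has an infinite stabilizer, and a variety lying in a hyperplane is unstable.

Benoist \cite{benoist} asked whether the moduli space of smooth complete intersections is always quasi-projective. The quotients that we need are supplied by a theorem of Seshadri \cite{seshadri}.

\medskip
$(*)$ \emph{Let $SL_{N+1}$ act on a projective $\mathbb{Z}$-scheme with an ample linearized line bundle. The stable geometric points form an open subscheme. This subscheme has a geometric quotient, which is quasi-projective over $\mathbb{Z}$.}
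\medskip

Together with Theorem \ref{main} this answers the question.

\begin{corollary}\label{moduli}
Let $n\geq1$ and $D\geq3$, and let $\mathcal{H}$ be the Hilbert scheme over $\mathbb{Z}$ of smooth complete intersections of degrees $d_1,\dots,d_c$ in $\PP^N$. The geometric quotient $\mathcal{H}/SL_{N+1}$ exists and is a quasi-projective scheme over $\mathbb{Z}$.
\end{corollary}

Over $\mathbb{C}$ the theorem has an analytic meaning. Let $\|\cdot\|_0$ denote the Mahler measure of a polynomial (see Section 2) and $\|\sigma\|$ the Hilbert--Schmidt norm of a matrix. We use the following result of Zhang \cite{zhang}; see also Luo \cite{luo}.

\medskip
$(**)$ \emph{If a complex variety $X\subset\PP^N$ is Chow stable, then some translate $\sigma X$, $\sigma\in G$, is balanced. That is,}
\[
\int_{\sigma X}\frac{x_i\overline{x}_j}{|x|^2}\,\omega_{FS}^n=\frac{D}{N+1}\,\delta_{ij}.
\]

\begin{corollary}\label{analytic}
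Let $X$ be a smooth complex complete intersection with $n\geq1$ and $D\geq3$.
\begin{itemize}
\item There are $\varepsilon=\varepsilon(N,d_1,\dots,d_c)>0$ and $C=C(X)$ such that
\begin{equation}\label{coercive}
\log\|\sigma\cdot R_X\|_0\geq\varepsilon\log\|\sigma\|-C\qquad\text{for all }\sigma\in G .
\end{equation}
\item $X$ can be balanced by a linear change of coordinates.
\item If $d_1+\dots+d_c\geq N+1$, then the hyperdiscriminant $\Delta_X$ is also stable.
\end{itemize}
\end{corollary}

\subsection{Discussion}
Mumford's proof rests on the discriminant, which is an invariant polynomial in the coefficients of $R_X$ when $c=1$. The same argument treats equal degrees if one uses the Grassmannian of equations in place of the Chow variety. The closest earlier work is that of Benoist \cite{benoist}. He proved quasi-projectivity when $d_1<d_2=\dots=d_c$, subject to a numerical condition, using an explicit compactification of the space of equations. He also proved inequalities for the weights of the individual equations, which give a necessary condition for Chow stability. In the notation of Section 2 one has
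\[
\frac{1}{D}\,w_r(R_X)\geq\sum_i\frac{w_r(F_i)}{d_i},
\]
and the inequality can be strict when the initial forms of the $F_i$ are not a regular sequence. Benoist bounds the right side from above. Chow stability requires an upper bound for the left side.

The relation between the stability of an intersection and that of its factors was studied by Ferretti \cite{ferretti} and Sano \cite{sano}. Such a comparison cannot decide our problem, because the equation of lowest degree of a smooth complete intersection may define a cone.

Over $\mathbb{C}$ there are other routes to quasi-projectivity: Viehweg's \cite{viehweg} when $K_X$ is semiample, and that of Bakker, Brunebarbe and Tsimerman \cite{bbt} when the period map is quasi-finite. Corollary \ref{moduli} is therefore of most interest in positive and mixed characteristic. Donaldson's theorem \cite{donaldson} gives Chow stability when there is a metric of constant scalar curvature and the automorphism group is discrete, but only for high powers of $\mathcal{O}_X(1)$. None of these results gives stability of the original embedding. Conversely, we make no claim about the K-stability of Fano complete intersections; see \cite{hu} for recent work on that question.

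Our argument can be phrased in the language of Paul \cite{paul}. There an energy is identified with a difference of logarithmic Mahler measures, and bounding it becomes the semistability of a \emph{pair} of polynomials. We do not look for an invariant that is nonzero on $R_X$. We place $R_X$ in a pair, semistable for a torus, whose other member is a product of simpler resultants. Additivity of weights splits the product, and the process can be repeated. Only the slope of the Mahler measure along one parameter subgroups enters, so the argument works over any field.

The other ingredients also have precedents. Successive projections were used by Mumford \cite{mumford} to prove the stability of curves. Matching the smallest weights with the largest is the mechanism behind Benoist's inequalities. Our bound for the degree of a projection is proved with the intersection algorithm of St\"uckrad and Vogel \cite{sv}; for curves it is related to Lazarsfeld's gonality bound \cite{lazarsfeld}. The new point is that this bound is governed by a stopped sequence of coin tosses, whose symmetry is just what is needed for an induction on the dimension.

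Section 2 contains the facts about pairs and weights that we use. In Section 3 we compare the resultant of $X$ with those of its linear sections and projections. Section 4 estimates the degrees of the projections. The theorem and its corollaries are proved in Section 5.

\section{Weights of Pairs}

Fix coordinates $x_0,\dots,x_N$, and let $T$ be the diagonal torus. We consider polynomials $P(p_1,\dots,p_c)$ in $c$ vectors $p_j\in\KK^{N+1}$. The \emph{weight} of a monomial is the vector $a\in\mathbb{Z}^{N+1}$ whose entry $a_i$ is its total degree in $x_i(p_1),\dots,x_i(p_c)$. For $P\neq0$ let $\mathcal{N}(P)$ be the convex hull of the weights of its monomials, and put
\[
w_r(P):=\min_{a\in\mathcal{N}(P)}\langle a,r\rangle,\qquad r=(r_0,\dots,r_N)\in\mathbb{R}^{N+1}.
\]
We call $r$ \emph{ordered} if $r_0\leq\dots\leq r_N$.

\begin{definition}[see {\cite[Section 2.1]{paul}}]
The pair $(P,Q)$ is \textbf{$T$-semistable} if $\mathcal{N}(P)\subset\mathcal{N}(Q)$. Equivalently, $w_r(Q)\leq w_r(P)$ for every $r$.
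\end{definition}

For a complex homogeneous polynomial, $\log\|P\|_0$ is the mean of $\log|P|$ over the unit sphere. On polynomials of a fixed degree $\|\cdot\|_0$ is comparable to any Hermitian norm \cite[Proposition 4.1]{paul}. Hence the substitution $x_i\mapsto t^{r_i}x_i$ turns $\log\|P\|_0$ into $w_r(P)\log t+O(1)$ as $t\to0^+$. The first part of the next lemma is thus the numerical form of the identity $\|PQ\|_0=\|P\|_0\|Q\|_0$.

\begin{lemma}\label{weights}
Let $P$ and $Q$ be nonzero polynomials over $\KK$.
\begin{enumerate}
\item $w_r(PQ)=w_r(P)+w_r(Q)$.
\item Let $P^{\mathrm{top}}$ be the sum of the terms of $P$ with $a_0$ maximal. Then $(P^{\mathrm{top}},P)$ is $T$-semistable.
\item Let $r$ be ordered. Let $P'$ be obtained from $P$ by substituting $x_N=0$ and $x_0=\sum_{i=1}^{N-1}\lambda_ix_i$. If $P'\neq0$, then
\[
w_r(P)\leq w_{(r_1,\dots,r_{N-1})}(P').
\]
\end{enumerate}
\end{lemma}

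\begin{proof}
The part of $PQ$ of least $r$-weight is the product of the corresponding parts of $P$ and $Q$, which gives (1). Every monomial of $P^{\mathrm{top}}$ occurs in $P$, which gives (2). Every monomial of $P'$ arises from a monomial of $P$ by replacing variables of weight $r_0$ with variables of weight at least $r_0$, which gives (3).
\end{proof}

\section{Resultants of Complete Intersections}

We refer to \cite{gkz} and \cite{mumford} for the basic properties of Chow forms. Let $Y\subset\PP^N$ be an effective cycle of dimension $n$ and codimension $c$. We regard $R_Y$ as a polynomial in $p_1,\dots,p_c$. It is a form of degree $\deg Y$ in the Pl\"ucker coordinates of $p_1\wedge\dots\wedge p_c$. It satisfies $R_{Y+Y'}=R_YR_{Y'}$ and is compatible with specialization of cycles. We set $R_Y=1$ if $c=0$ or $Y=0$.

A Pl\"ucker coordinate involves $c$ distinct indices. For ordered $r$ this gives
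\begin{equation}\label{trivial}
w_r(R_Y)\leq\deg(Y)\,(r_{n+1}+\dots+r_N).
\end{equation}
By the Hilbert--Mumford criterion, $Y$ is Chow stable if and only if
\begin{equation}\label{HM}
w_r(R_Y)<\frac{c\deg Y}{N+1}\,(r_0+\dots+r_N)
\end{equation}
in every system of coordinates and for every nonconstant ordered $r$. Adding a constant to all the $r_i$ changes both sides by the same amount.

For a smooth complete intersection $X$ we have
\begin{equation}\label{res}
R_X(p_1,\dots,p_c)=\operatorname{Res}_z\Big(F_1\big(\textstyle\sum z_jp_j\big),\dots,F_c\big(\textstyle\sum z_jp_j\big)\Big),
\end{equation}
where $\operatorname{Res}$ is the resultant of $c$ forms in $c$ variables. Indeed, the two sides have the same zeros and the same degree, and $R_X$ has no repeated factor.

It is convenient to call $c$ forms without a common zero on $\PP^{c-1}$ a smooth complete intersection of dimension $-1$. We define its resultant by (\ref{res}). This is a nonzero multiple of $\det(p_1,\dots,p_c)^D$, so the two sides of (\ref{HM}), with $\deg Y=D$, are equal in this case.

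\subsection{Linear Sections}

\begin{proposition}\label{section}
Let $X$ be a smooth complete intersection of dimension $n\geq1$. Let $H$ be any hyperplane and let $H'$ be a general hyperplane of $H$. Then $X':=X\cap H'$ is a smooth complete intersection of dimension $n-2$ in $H'\cong\PP^{N-2}$. If $H=\{x_N=0\}$ and $r$ is ordered, then in the coordinates $x_1,\dots,x_{N-1}$ on $H'$ we have
\[
w_r(R_X)\leq w_{(r_1,\dots,r_{N-1})}(R_{X'}).
\]
\end{proposition}

\begin{proof}
We recall the well known proof that $H=\{\ell=0\}$ is tangent to $X$ at only finitely many points. At a point of tangency $[v]$ there is a unique expression $\ell=\sum_ia_i(v)\,dF_i(v)$, since the $dF_i(v)$ are independent. On the reduced locus of tangency, $a_i$ is a section of $\mathcal{O}(1-d_i)$. If this closed locus contained a curve, all the $a_i$ would vanish on it, because $d_i\geq2$. This would give $\ell=0$.

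A general $H'$ misses the points of tangency. By Bertini's theorem it is transverse to the rest of $X\cap H$. This proves the first assertion. If $H=\{x_N=0\}$, then $H'$ has an equation $x_0=\sum_{i=1}^{N-1}\lambda_ix_i$. By (\ref{res}), $R_{X'}$ is the restriction of $R_X$ to vectors in $H'$. Now apply Lemma \ref{weights}(3).
\end{proof}

\begin{corollary}\label{half}
If $X$ is a smooth complete intersection of dimension $n$ and $\Pi$ is a linear subspace of dimension at most $c-1$, then $\dim(X\cap\Pi)\leq\lfloor n/2\rfloor$.
\end{corollary}

\begin{proof}
We give the empty set dimension $-1$. The claim is clear for $n=-1$ and $n=0$. For $n\geq1$ choose $H\supset\Pi$. Passing to $H'$ lowers $n$ by two and lowers $\dim(X\cap\Pi)$ by at most one, so the claim follows by induction.
\end{proof}

\subsection{Projections}
For $0\leq b\leq c$, let $Y_b$ be the direct image of the cycle $Y$ under the rational map
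\[
[x_0:\dots:x_N]\longmapsto[x_b:\dots:x_N].
\]
A component contributes zero if the map is undefined on it or has positive dimensional general fibers on it. Thus $Y_b$ is an effective cycle of dimension $n$ and codimension $c-b$ in $\PP^{N-b}$, and $Y_{b+1}=(Y_b)_1$. Write $D_b:=\deg Y_b$.

\begin{proposition}\label{projection}
Let $Y$ be an effective cycle of codimension $c\geq1$ and let $r$ be ordered. Then
\begin{equation}\label{onestep}
w_r(R_Y)\leq D_1r_0+w_{(r_1,\dots,r_N)}(R_{Y_1})+(D_0-D_1)(r_{n+1}+\dots+r_N).
\end{equation}
Consequently
\begin{equation}\label{chain}
w_r(R_Y)\leq\sum_{b=0}^{c-1}\Big(D_{b+1}\,r_b+(D_0-D_{b+1})\,r_{n+1+b}\Big).
\end{equation}
\end{proposition}

\begin{proof}
Let $\widehat Y_1$ be the cycle $Y_1$ placed in the hyperplane $\{x_0=0\}$ of $\PP^N$. The polynomial $R_Y^{\mathrm{top}}$ is the resultant of the limit, as $t\to0$, of the cycles $\operatorname{diag}(t,1,\dots,1)\,Y$. This limit has the form $\widehat Y_1+C$ with $C$ effective.

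To see this we may assume that $Y$ is a variety other than the point $[1:0:\dots:0]$. Take the closure in $Y\times\mathbb{A}^1\times\PP^N$ of the graph of
\[
(y,t)\longmapsto[ty_0:y_1:\dots:y_N].
\]
The limit cycle is the direct image in $\PP^N$ of the fiber over $t=0$. That fiber is effective and contains the graph of the projection as a component, which proves the assertion.

By Lemma \ref{weights}(2), the pair $(R_{\widehat Y_1}R_C\,,\,R_Y)$ is $T$-semistable. By Lemma \ref{weights}(1),
\[
w_r(R_Y)\leq w_r(R_{\widehat Y_1})+w_r(R_C).
\]
The cycle $C$ has degree $D_0-D_1$, and we bound the last term by (\ref{trivial}). A plane meets $\widehat Y_1$ exactly when its intersection with $\{x_0=0\}$ meets $Y_1$. Hence $R_{\widehat Y_1}$ is obtained from $R_{Y_1}$ by replacing each Pl\"ucker coordinate $\xi_J$ with $\xi_{\{0\}\cup J}$; for $c=1$ it is $x_0^{D_1}$. Therefore
\[
w_r(R_{\widehat Y_1})=D_1r_0+w_{(r_1,\dots,r_N)}(R_{Y_1}),
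\]
and (\ref{onestep}) follows.

Now apply (\ref{onestep}) to $Y_0,\dots,Y_{c-1}$ in turn. The step from $Y_b$ to $Y_{b+1}$ contributes
\[
D_{b+1}r_b+(D_b-D_{b+1})(r_{n+1+b}+\dots+r_N).
\]
The sum of these contributions is the right side of (\ref{chain}).
\end{proof}

One family of weights must be treated separately.

\begin{corollary}\label{extreme}
Let $X$ be a smooth complete intersection with $D\geq3$, and assume $n\geq1$ or $c=1$. If $r=(-a,0,\dots,0,a)$ with $a>0$, then $w_r(R_X)<0$.
\end{corollary}

\begin{proof}
The number $D-D_1$ is the multiplicity of $X$ at $[1:0:\dots:0]$, so it is at most one. We claim that $w_{(0,\dots,0,a)}(R_{X_1})=0$. This is trivial if $c=1$. Otherwise $n\geq1$, so $X$ is irreducible and lies in no hyperplane. Then $X_1$ meets $\{x_N=0\}$ properly, and some $(c-2)$-plane in that hyperplane misses $X_1$. So $R_{X_1}$ has a monomial free of $x_N$, which proves the claim. Now (\ref{onestep}) gives
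\[
w_r(R_X)\leq a(D-2D_1)\leq a(2-D)<0.\qedhere
\]
\end{proof}

\section{Degrees of Inner Projections}

To use (\ref{chain}) we must bound the loss of degree under a projection whose center may meet $X$ in an arbitrary subscheme. Toss a fair coin repeatedly, and let $A_t$ be the number of heads among the first $t$ tosses.

\begin{proposition}\label{degree}
Let $X$ be a smooth complete intersection. Let $\Pi$ be a linear subspace of dimension $b\leq c-1$, and suppose that $\dim(X\cap\Pi)\leq e$, where $0\leq e\leq b$. If $D'$ is the degree of the direct image of $X$ under projection from $\Pi$, then
\[
1-\frac{D'}{D}\leq\rho:=\Pr(A_{c-b+e}\leq e).
\]
\end{proposition}

\begin{proof}
Let $Z$ be the scheme $X\cap\Pi$ and $h$ the hyperplane class. We use two facts about Segre classes. The first is the formula \cite[Proposition 4.4]{fulton}
\[
D-D'=\int(1+h)^n\cap s(Z,X).
\]
The second is that $c(T_M|_Z)\cap s(Z,M)$ is the same for all smooth $M$ containing $Z$ as a closed subscheme \cite[Example 4.2.6]{fulton}. Apply this to $M=X$ and $M=\Pi$, where
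\[
c(T_X)=\frac{(1+h)^{N+1}}{\prod_i(1+d_ih)},\qquad c(T_\Pi)=(1+h)^{b+1}.
\]
For a subvariety $Y\subset\Pi$, let $s(Y)$ be the image of $s(Z\cap Y,Y)$ in the Chow group of $\Pi$, and set
\[
\Gamma_t(Y):=\int(1+h)^{b-c}\prod_{i=1}^{t}(1+d_ih)\cap s(Y).
\]
The two facts give $D-D'=\Gamma_c(\Pi)$. The proposition is therefore the case $Y=\Pi$ of the following claim.

\medskip
\emph{Let $Y\subset\Pi$ be a subvariety of dimension $a$, and put $t=c-b+a$. Suppose that the scheme $Z\cap Y$ is defined in $Y$ by forms $G_1,\dots,G_t$ of degrees $d_1,\dots,d_t$. Then $\Gamma_t(Y)\leq\rho\,d_1\cdots d_t\deg Y$.}
\medskip

Suppose first that $Y\subset Z$. Then $a\leq e$ and $s(Y)=[Y]$. Writing $1+d_ih=(1+h)+(d_i-1)h$, we find
\[
(1+h)^{a-t}\prod_{i=1}^t(1+d_ih)=\sum_{I\subset\{1,\dots,t\}}h^{|I|}(1+h)^{a-|I|}\prod_{i\in I}(d_i-1).
\]
The coefficient of $h^a$ is $\sum_{|I|\leq a}\prod_{i\in I}(d_i-1)$. Divided by $d_1\cdots d_t$, this is the probability of at most $a$ successes in $t$ independent trials with success probabilities $1-1/d_i\geq1/2$. That probability is at most
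\[
\Pr(A_t\leq a)\leq\Pr(A_{t+e-a}\leq e)=\rho .
\]

For $Y\not\subset Z$ we use induction on $a$. If $a=0$, then $s(Y)=0$ and there is nothing to prove. If $a\geq1$, let $\pi:\widetilde Y\to Y$ be the blow up of $Z\cap Y$, with exceptional divisor $E$, possibly empty. Since $d_t$ is the largest of the degrees, the forms
\[
g=\sum_{i=1}^tB_iG_i,\qquad\deg B_i=d_t-d_i,
\]
define a linear system without base points in the class $d_th-E$. Choose $g$ general. Then the scalar $B_t$ is nonzero, and $\pi^*\operatorname{div}(g)=E+M$, where no component of $M$ lies in $E$.

Write $[\operatorname{div}(g)]=\sum_\alpha\mu_\alpha[Y_\alpha]$. The components contained in $Z$ make up $\pi_*[E]$. The others are the birational images of the components of $M$. By the birational invariance of Segre classes,
\begin{align*}
\sum_\alpha\mu_\alpha\,s(Y_\alpha)&=\pi_*\Big(\Big(E+\frac{E}{1+E}\,(d_th-E)\Big)\cap[\widetilde Y]\Big)\\
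&=(1+d_th)\cap\pi_*\Big(\frac{E}{1+E}\cap[\widetilde Y]\Big)=(1+d_th)\cap s(Y).
\end{align*}
Hence $\Gamma_t(Y)=\sum_\alpha\mu_\alpha\Gamma_{t-1}(Y_\alpha)$. Since $g$ vanishes on $Y_\alpha$ and $B_t\neq0$, the scheme $Z\cap Y_\alpha$ is defined by $G_1,\dots,G_{t-1}$. The induction hypothesis applies to each $Y_\alpha$, and $\sum_\alpha\mu_\alpha\deg Y_\alpha=d_t\deg Y$. This proves the claim.
\end{proof}

The bounds for the different values of $b$ are the tail probabilities of a single random variable.

\begin{definition}\label{game}
Put $k:=\lfloor n/2\rfloor+1$. Stop tossing the coin after $c$ tosses or at the $k$-th head, whichever comes first. Let $S$ be the number of heads and $U$ the number of tails obtained.
\end{definition}

\begin{theorem}\label{estimate}
Let $X$ be a smooth complete intersection of dimension $n\geq0$ and let $r$ be ordered. Then
\[
\frac1D\,w_r(R_X)\leq(r_0+\dots+r_N)-\EE\,(r_{c-U}+\dots+r_{N-U}).
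\]
\end{theorem}

\begin{proof}
Fix $0\leq b\leq c-1$ and put $e=\min(b,k-1)$. The cycle $X_{b+1}$ is the projection of $X$ from a $b$-plane. By Corollary \ref{half}, this plane meets $X$ in dimension at most $e$.

We have $U\geq c-b$ exactly when the $(c-b)$-th tail occurs within $c$ tosses and before the $k$-th head. This says that at most $e$ heads precede it, that is, $A_{c-b+e}\leq e$. Proposition \ref{degree} therefore gives $1-D_{b+1}/D\leq\Pr(U\geq c-b)$. Since $r_{n+1+b}\geq r_b$, it follows from (\ref{chain}) that
\begin{align*}
\frac1D\,w_r(R_X)&\leq\sum_{b=0}^{c-1}\Big(\Pr(U<c-b)\,r_b+\Pr(U\geq c-b)\,r_{n+1+b}\Big)\\
&=\EE\Big(\sum_{i<c-U}r_i+\sum_{i>N-U}r_i\Big).\qedhere
\end{align*}
\end{proof}

\section{Chow Stability and Properness of the Mahler Measure}

\begin{proof}[Proof of Theorem \ref{main}]
We fix the degrees and use induction on $n$. Choose any coordinates, and let $r$ be ordered with
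\[
r_0+\dots+r_N=0,\qquad w_r(R_X)\geq0 .
\]
By (\ref{HM}) we must show that $r=0$. Theorem \ref{estimate} tells us that
\begin{equation}\label{W}
W:=\EE\,(r_{c-U}+\dots+r_{N-U})\leq0 .
\end{equation}

\emph{Step 1: dimension zero.} The case $c=1$ follows from Corollary \ref{extreme}. Let $N=c\geq2$. For $1\leq j\leq N$ we have
\[
\Pr(U\geq j)=2^{-j}<1-\frac{j}{N+1}.
\]
Indeed the inequality holds for $j=1$ and $j=N$, and it holds in between by convexity. If $r$ is not constant, then
\begin{align*}
W&=r_N-\sum_{j=1}^N2^{-j}(r_{N+1-j}-r_{N-j})\\
&>r_N-\sum_{j=1}^N\Big(1-\frac j{N+1}\Big)(r_{N+1-j}-r_{N-j})=\frac{r_0+\dots+r_N}{N+1}=0 .
\end{align*}
This contradicts (\ref{W}).

From now on $n\geq1$. By Corollary \ref{extreme} it is enough to prove that
\begin{equation}\label{goal}
r_1=\dots=r_{N-1}=0 .
\end{equation}

\emph{Step 2: the induction hypothesis.} For $0\leq j\leq k$ put
\[
m_j:=r_j+\dots+r_{N-j},
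\]
an empty sum being zero. Thus $m_0=0$. Let $1\leq j\leq(n+1)/2$. Applying Proposition \ref{section} $j$ times gives a smooth complete intersection $X^{(j)}$ of dimension $n-2j\geq-1$ with
\begin{equation}\label{slices}
0\leq w_r(R_X)\leq w_{(r_j,\dots,r_{N-j})}(R_{X^{(j)}})\leq\frac{cD}{N+1-2j}\,m_j .
\end{equation}
The last inequality is the induction hypothesis, or an equality in dimension $-1$. Consequently $m_j\geq0$ for $j\leq k-1$, and also $m_k\geq0$ if $n$ is odd. Set
\[
\delta:=\max(0,-m_k).
\]
If $n\geq2$, then $X^{(1)}$ is stable, so (\ref{goal}) will follow from (\ref{slices}) once we know that $m_1=0$.

\emph{Step 3: a lower bound for $W$.} List the weights in decreasing order, $\psi_i:=r_{N+1-i}$ for $1\leq i\leq N+1$, and put $\Psi(j):=\psi_1+\dots+\psi_j$. The function $\Psi$ is concave, and
\[
m_j=\Psi(N+1-j)-\Psi(j),\qquad W=\EE\,\Psi(U+n+1)-\EE\,\Psi(U).
\]
We compare both terms of $W$ with $\EE\,\Psi(S)$.

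If $S=j<k$, then $U=c-j$, and so $\Psi(U+n+1)=\Psi(S)+m_j$. If $S=k$, then $U\leq c-k$, and so $k\leq U+n+1\leq N+1-k$. In that case concavity gives
\begin{equation}\label{concave}
\Psi(U+n+1)\geq\min\big(\Psi(k),\Psi(N+1-k)\big)=\Psi(S)-\delta .
\end{equation}

Each toss that is performed is equally likely to be a head or a tail, so $\EE S=\EE U$. Hence
\[
\EE\,\Psi(S)-\EE\,\Psi(U)=\sum_{i=1}^{N+1}\big(\Pr(S\geq i)-\Pr(U\geq i)\big)(\psi_i-\psi_k).
\]
We have $S=\min(A_c,k)$ and $U\leq c-A_c$, and $c-A_c$ has the same law as $A_c$. So the terms with $i\leq k$ are nonnegative. For $i>k$ we have $\Pr(S\geq i)=0$. Write
\[
\omega_j:=\psi_k-\psi_{k+j}\quad(0\leq j\leq c),\qquad q:=\Pr(A_c\geq k).
\]
The $\omega_j$ are nonnegative and nondecreasing. Combining the two comparisons, we obtain
\begin{equation}\label{lower}
W\geq\sum_{j=0}^{k-1}\Pr(A_c=j)\,m_j+\sum_{j=1}^{c}\Pr(U\geq k+j)\,\omega_j-q\delta .
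\end{equation}

\emph{Step 4: the case $\delta=0$.} This includes every odd $n$. All terms on the right of (\ref{lower}) are nonnegative. By (\ref{W}) they all vanish, and equality holds in every estimate of Step 3.

If $n\geq2$, then $k\geq2$, and $\Pr(A_c=1)>0$ gives $m_1=0$. If $n=1$, then $k=1$. On the event $S=1$ the variable $U$ takes each of the values $0,\dots,c-1$ with positive probability. Equality in (\ref{concave}) gives $\Psi(j)=\Psi(1)$ for $2\leq j\leq c+1=N$, which is (\ref{goal}).

\emph{Step 5: the case $\delta>0$.} Now $n=2k-2$ with $k\geq2$, and
\[
-\delta=m_k=\psi_{k+1}+\dots+\psi_{k+c-1}.
\]
In particular $c\geq2$ and $\alpha:=\psi_{k+c}<0$. Also $m_{k-1}=\psi_k-\delta+\alpha$.

The section $X^{(k-1)}$ has dimension zero, and its weights are $\psi_k,\dots,\psi_{k+c}$. Let $\xi$ denote the number of tails in Definition \ref{game} for dimension zero. Then $\Pr(\xi=j)=\Pr(\xi>j)=2^{-j-1}$ for $0\leq j\leq c-1$. By (\ref{slices}) and Theorem \ref{estimate} applied to $X^{(k-1)}$,
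\[
0\leq m_{k-1}-\EE\,\psi_{k+\xi}=\alpha-\delta+\EE\,\omega_\xi .
\]
For any $0\leq t\leq c-1$ we have
\[
\EE\,\omega_\xi\leq\sum_{j=1}^t2^{-j-1}\omega_j+2^{-t-1}\omega_c,\qquad\omega_c=m_{k-1}+\delta-2\alpha .
\]
Since $(1-2^{-t})\alpha\leq0$, these inequalities give
\begin{equation}\label{run}
\sum_{j=1}^t2^{-j}\omega_j\geq2\delta-2^{-t}(m_{k-1}+\delta).
\end{equation}

We use (\ref{run}) to bound the second sum in (\ref{lower}). Put $c':=\min(c,2k-1)$. For $k\leq l\leq c'$, consider the event that the $k$-th tail occurs at toss $l$. These events are disjoint and have probabilities $\binom{l-1}{k-1}2^{-l}$. On such an event only $l-k<k$ heads have occurred by toss $l$. If $j\leq c-l$ and the next $j$ tosses are tails, then $U\geq k+j$. Therefore
\begin{align*}
\sum_{j=1}^c\Pr(U\geq k+j)\,\omega_j&\geq\sum_{l=k}^{c'}\binom{l-1}{k-1}2^{-l}\sum_{j=1}^{c-l}2^{-j}\omega_j\\
&\geq2q'\delta-p'(m_{k-1}+\delta),
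\end{align*}
where
\[
q':=\sum_{l=k}^{c'}\binom{l-1}{k-1}2^{-l}=\Pr(A_{c'}\geq k),\qquad
p':=2^{-c}\sum_{l=k}^{c'}\binom{l-1}{k-1}=2^{-c}\binom{c'}{k}.
\]
Put $p:=\Pr(A_c=k-1)=2^{-c}\binom c{k-1}$. Then (\ref{W}) and (\ref{lower}) give
\begin{equation}\label{final}
0\geq\sum_{j=0}^{k-2}\Pr(A_c=j)\,m_j+(p-p')\,m_{k-1}+(2q'-p'-q)\,\delta .
\end{equation}

All the coefficients in (\ref{final}) are nonnegative. First, $c'\leq2k-1$ gives $\binom{c'}k\leq\binom{c'}{k-1}\leq\binom c{k-1}$, so $p'\leq p$. Next, if $c\leq2k-1$, then $q'=q$ and
\[
2q'-p'-q=\Pr(A_c>k)\geq0 .
\]
If $c\geq2k$, then $2q'=1\geq p+q\geq p'+q$. Hence every term on the right of (\ref{final}) vanishes.

If $k\geq3$, the first sum gives $m_1=0$. If $k=2$ and $c\neq3$, then
\[
2^c(p-p')=c-\binom{\min(c,3)}{2}>0,
\]
and again $m_1=0$. If $k=2$ and $c=3$, the last term equals $\delta/8>0$, so this case cannot occur. By Step 2 we obtain (\ref{goal}), and the theorem is proved.
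\end{proof}

\begin{proof}[Proof of Corollary \ref{moduli}]
The scheme $\mathcal{H}$ is irreducible, smooth and quasi-projective over $\mathbb{Z}$, and locally on $\mathcal{H}$ the universal family is defined by $c$ equations (see \cite{benoist}). Formula (\ref{res}) defines local morphisms from $\mathcal{H}$ to the projective space $\mathbf{P}$ of Chow forms over $\mathbb{Z}$. They agree on geometric points and $\mathcal{H}$ is reduced, so they glue to an equivariant morphism $\mathcal{H}\to\mathbf{P}$. It is injective on geometric points, hence quasi-finite.

Let $\overline{\mathcal{H}}$ be the normalization of the closure of the image in the function field of $\mathcal{H}$. It is finite over $\mathbf{P}$. By Zariski's Main Theorem it contains $\mathcal{H}$ as an open subscheme. The action extends to $\overline{\mathcal{H}}$ because $SL_{N+1}\times\overline{\mathcal{H}}$ is normal. The pullback of $\mathcal{O}_{\mathbf{P}}(1)$ is ample and linearized, and a point of $\overline{\mathcal{H}}$ has the same Hilbert--Mumford weights as its image in $\mathbf{P}$. By Theorem \ref{main}, $\mathcal{H}$ is an invariant open subset of the stable locus. Its image in the quotient given by $(*)$ is therefore open, and is a geometric quotient of $\mathcal{H}$.
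\end{proof}

\begin{proof}[Proof of Corollary \ref{analytic}]
For fixed $N$ and fixed degrees, only finitely many polytopes can occur as $\mathcal{N}(\sigma\cdot R_X)$. By Theorem \ref{main} there is thus an $\varepsilon>0$, depending only on these data, such that
\[
w_r(\sigma\cdot R_X)\leq-\varepsilon\max_i|r_i|\qquad\text{whenever }\sigma\in G\text{ and }\textstyle\sum_ir_i=0 .
\]
Fix a unitarily invariant Hermitian norm on polynomials. Write $\sigma=u'\operatorname{diag}(e^{r_0},\dots,e^{r_N})\,u$ with $u,u'\in SU(N+1)$. The diagonal matrix multiplies the component of weight $a$ by $e^{-\langle a,r\rangle}$. For $u$ near a given $u_0$, the weight components that are nonzero for $u_0\cdot R_X$ stay bounded away from zero for $u\cdot R_X$. By compactness of $SU(N+1)$,
\[
\log\|\sigma\cdot R_X\|\geq\varepsilon\max_i|r_i|-C .
\]
Since $\log\|\sigma\|\leq\max_i|r_i|+\frac12\log(N+1)$ and $\|\cdot\|_0$ is comparable to $\|\cdot\|$, this proves (\ref{coercive}). For the same reason (\ref{coercive}) holds when $R_X$ is written in the coordinates of $n+1$ hyperplanes, as in \cite{paul}.

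The second assertion is $(**)$.

For the third, recall that $\Delta_X$ is the equation of the $c$-planes that fail to meet $X$ transversally. Paul's identity \cite[Section 5]{paul}, which refines \cite[Theorem A]{paul2012}, states that for a smooth linearly normal $X$ the Mabuchi energy $\nu(\sigma)$ of $\sigma^*\omega_{FS}|_X$ satisfies
\[
D^2(n+1)\,\nu(\sigma)=\deg(R_X)\log\frac{\|\sigma\cdot\Delta_X\|_0^2}{\|\Delta_X\|_0^2}-\deg(\Delta_X)\log\frac{\|\sigma\cdot R_X\|_0^2}{\|R_X\|_0^2},
\]
both polynomials being written in hyperplane coordinates. A complete intersection of positive dimension is linearly normal. If $\sum d_i\geq N+1$, the hyperplane class contains a K\"ahler--Einstein metric by the theorems of Aubin and Yau, and so the Mabuchi energy is bounded below \cite{li}. By (\ref{coercive}), $\|\sigma\cdot\Delta_X\|_0\to\infty$ as $\|\sigma\|\to\infty$. The orbit map of $\Delta_X$ is therefore proper, so $\Delta_X$ is stable.
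\end{proof}

\end{document}
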